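# Masures and valued root data: a Bruhat–Tits classification in 2-spherical type

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The theory of Euclidean buildings rests on two theorems. Bruhat and Tits attach a building to every valued root datum [BT72]. Tits shows that every irreducible Euclidean building of dimension at least 3 arises in this way [Ti86]. We prove analogues for masures (affine ordered hovels), where the vectorial Weyl group $W$ is infinite.

**Previous results.** Masures were constructed for split Kac–Moody groups by Gaussent and Rousseau [GR, Ro16], and for almost split groups by Charignon and Rousseau [Ch, Ro17]. These constructions use the Kac–Moody algebra. Hébert simplified the axioms [He22]; see [He26] for a recent account. Ciobotaru, Mühlherr and Rousseau [CR, CMR] give conditions under which a group that is strongly transitive at infinity is strongly transitive on the masure. They assume that such a group is given.

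Rousseau posed the classification problem in [Ro11, 4.12]. He observed that it was blocked because no masure had been attached to an abstract valued root datum. Charignon asked whether every valued root datum has the "good family of parahoric subgroups" needed for this [Ch, 5.6]. To my knowledge both problems have remained open, and masures have not been classified for any infinite irreducible $W$.

**Results.** Say that the type is *of higher rank* if $W$ is infinite, irreducible and 2-spherical, that is, $a_{ij}a_{ji}\le3$ for $i\neq j$. The rank is then at least 3. This includes all affine types of rank at least 3 and all connected simply laced types with $W$ infinite.

**Theorem A.** *Let $X$ be a thick masure of higher rank. The root groups of the twin building $\partial X$ lift canonically to $\operatorname{Aut}(X)$. They form a valued root datum whose masure is $X$. In particular, $\operatorname{Aut}(X)$ is strongly transitive on $X$.*

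In irreducible type a valuation is either discrete or dense. Call a discrete valuation *locally algebraic* if each irreducible rank 2 residue, with its valuation, comes from an absolutely simple group $\mathbf G$ over a discretely valued field $K$, where either $\mathbf G$ is split or $K$ is complete with perfect residue field. The pair $(\mathbf G,K)$ may depend on the residue.

**Theorem B.** *A valued root datum of higher rank has a unique masure if its valuation is dense or locally algebraic.*

Call a masure *locally finite and complete* if each wall tree (see §2) is a locally finite simplicial tree, all of whose ends are chambers at infinity. For such masures we scale the roots so that the walls are the hyperplanes $\alpha=k$, $k\in\mathbb Z$, and we use the minimal realization of the Cartan matrix.

**Theorem C (classification).** *Consider thick masures of higher rank, up to isomorphism.*

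1. *A masure is determined by its valued twin building at infinity.*
2. *The masures that are not semi-discrete correspond bijectively to the densely valued Moufang twin buildings.*
3. *The map $X\mapsto\partial X$ is a bijection from the locally finite complete masures onto the thick twin buildings whose irreducible rank 2 residues are buildings of absolutely simple groups over non-Archimedean local fields.*
4. *If the diagram is a simply laced tree with a branch vertex, such as $\tilde E_8$ or $E_{10}$, the masures correspond bijectively to the non-trivially real-valued fields. They are the masures of the split Kac–Moody groups.*

**Theorem D.** *There is a discretely valued root datum of type $\tilde A_1$, with root groups isomorphic to $\mathbb Q$, that has no masure.*

Thus the Bruhat–Tits existence theorem does not extend to all types. The example also answers Charignon's question negatively.

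In higher rank, I do not prove existence for discrete valuations that are not locally algebraic. Theorems A and C(1) have no such restriction.

## 2. Conventions

Let $V$ be a finite-dimensional real vector space with linearly independent simple roots $(\alpha_i)_{i\in I}$ and linearly independent simple coroots $(\alpha_i^\vee)$, defining a generalized Cartan matrix. Write $\Phi$ for the real roots, $r_i$ for the simple reflections, $C$ for the open fundamental chamber, and $V_0=\bigcap\ker\alpha_i$. The model apartment $\mathbb A$ is $V$ with a family of walls.

We write $x\le y$ if $y-x\in\sum\mathbb R_{\ge0}\alpha_i^\vee$. Thus $w\xi\le\xi$ for $\xi\in C$ and $w\in W$.

### Masures

We use the vocabulary of [CR, §2]. All isomorphisms are vectorially Weyl. By [He22], a masure is a set covered by apartments of type $\mathbb A$ such that:

- **(M1)** The intersection of two apartments is a finite intersection of half-apartments, and is fixed by a Weyl isomorphism between them.
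- **(M2)** A splayed chimney germ, together with a face or a solid chimney germ, lies in some apartment.

A group is *strongly transitive* if it induces isomorphisms as in (M1) for all pairs of apartments.

We use the following facts from [Ro11, 2.9, 3.7, 4.6]. The sector germs are the chambers of a twin building $\partial X$, whose twin apartments correspond to the apartments of $X$. For opposite panels $\sigma,\sigma'$, the union of the apartments containing both is the product of an $\mathbb R$-tree, the *wall tree*, with an affine space. The chambers of $\sigma$ are ends of this tree, and these apartments correspond to the lines joining two of them. If $X$ is thick, every wall corresponds to a branch point.

Let $\rho_\pm:X\to\mathbb A$ be the retractions centred at the germs of $\pm C$. The next lemma is known from Hébert's work.

**Lemma 2.1.** *If $\rho_+(y)=\rho_-(y)$, then $y\in\mathbb A$.*

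*Proof.* Fix $\xi\in C$. In an apartment containing $y$ and the germ of $-C$, put $y_t=y-t\xi$. For large $t$ this is the point $\rho_-(y)-t\xi$ of $\mathbb A$. By (M1), (M2) and compactness, $\rho_+(y_t)$ is piecewise affine with derivatives in $-W\xi$. So $\rho_+(y_t)+t\xi$ is non-decreasing, and the hypothesis makes it constant.

Let $t_0\ge 0$ be minimal with $y_{t_0}\in\mathbb A$, and suppose $t_0>0$. Some apartment contains the germ of $C$ and a segment $[y_{t_0},y_{t_0-\varepsilon}]$. By (M1) it contains $y_{t_0}+\overline C$. As $\rho_+$ is injective on it, $y_{t_0-\varepsilon}=y_{t_0}+\varepsilon\xi\in\mathbb A$, a contradiction. ∎

### Valued root data

A *root datum* is an RGD system $(G,(U_\alpha)_{\alpha\in\Phi},T)$ [AB, Ch. 8]. For $u\in U_\alpha^*=U_\alpha\setminus\{1\}$ there is the usual element $m(u)=u'uu''$ with $u',u''\in U_{-\alpha}$, and $m(u')=m(u'')=m(u)$. The group $N$ generated by $T$ and the $m(u)$ satisfies $N/T=W$. We have
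$$U^+\cap U^-=1,\qquad U^+U^-\cap N=1.\tag{1}$$

For spherical $J\subset I$ we have the Levi subgroup $L_J$ and its subgroups $N_J$ and $U_J^\pm$. Moreover $U^\pm=U_J^\pm\ltimes Q_J^\pm$, where $L_J$ normalizes $Q_J^\pm$ [Ré, 6.2]. Write $\pi_i:U^+\to U_{\alpha_i}$ for the projection with kernel $Q_i^+$.

A *valuation* consists of an affine action of $N$ on $\mathbb A$, with linear part $N\to W$, and non-constant maps $\varphi_\alpha:U_\alpha^*\to\mathbb R$. Put $D(u)=\{x:\alpha(x)+\varphi_\alpha(u)\ge0\}$ and $D(1)=\mathbb A$. We require:

- **(V1)** $U_{\alpha,x}=\{u\in U_\alpha:x\in D(u)\}$ is a subgroup.
- **(V2)** $D(nun^{-1})=nD(u)$ for $n\in N$, and $m(u)$ acts as the reflection in $\partial D(u)$.
- **(V3)** If $J$ is spherical of rank 2 and $\alpha\neq\pm\beta$ lie in $\Phi_J$, then $[U_{\alpha,x},U_{\beta,x}]$ lies in the group generated by the $U_{\gamma,x}$ with $\gamma\in\mathbb R_{>0}\alpha+\mathbb R_{>0}\beta$.

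These are the Bruhat–Tits axioms, with the commutator axiom imposed only in spherical rank 2. Note that $D(u')=D(u'')$ is the half-space opposite to $D(u)$.

The walls are the hyperplanes $\partial D(u)$, and we take the origin to be special. Each set $\varphi_\alpha(U_\alpha^*)$ is stable under reflection in its own elements, so it is discrete or dense. By (V2), in irreducible type the same alternative holds for all $\alpha$.

A *masure of the valued root datum* is a masure containing $\mathbb A$ as an apartment, with an action of $G$ such that $G$ is transitive on apartments, $N$ acts on $\mathbb A$ as prescribed, and each root element $u$ fixes $D(u)$ pointwise.

## 3. A criterion for the existence of a masure

In this section the type is arbitrary. Call a family of subgroups $H_x^\pm\le U^\pm$, $x\in\mathbb A$, *admissible* if for all $x$ and $i$:

- **(A1)** $H_x^\pm=U_{\pm\alpha_i,x}\ltimes(H_x^\pm\cap Q_i^\pm)$;
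- **(A2)** $n(H_x^\pm\cap Q_i^\pm)n^{-1}=H_{nx}^\pm\cap Q_i^\pm$ for $n\in N_i$.

**Theorem 3.1.** *A valued root datum has a masure if and only if it has an admissible family. The masure is then unique and thick, its twin building at infinity is that of $G$, and $G$ is strongly transitive on it.*

Assume first that an admissible family exists. Let $N_x$ be the stabilizer of $x$ in $N$. Put
$$P_x=\langle N_x,\,U_{\alpha,x}:\alpha\in\Phi\rangle,\qquad U_x^\pm=P_x\cap U^\pm.$$
The next two lemmas adapt arguments of [BT72] and [GR].

**Lemma 3.2.** *The family $(U_x^\pm)$ is admissible. Moreover $P_x=U_x^\pm U_x^\mp N_x$ and $P_x\cap U^\pm N=U_x^\pm N_x$.*

*Proof.* We claim that the set $Z=nH^+_{n^{-1}x}H^-_{n^{-1}x}n^{-1}N_x$ does not depend on $n\in N$. It suffices to compare $n=1$ with $n\in N_i\setminus T$.

By (A1) and (A2), the groups $S^\pm=H_x^\pm\cap Q_i^\pm$ are normalized by both $U_{\alpha_i,x}$ and $U_{-\alpha_i,x}$. The two sets are therefore
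$$S^+S^-U_{\alpha_i,x}U_{-\alpha_i,x}N_x\quad\text{and}\quad S^+S^-U_{-\alpha_i,x}U_{\alpha_i,x}N_x.$$
They are equal by the rank one case of [BT72, 6.4.9].

Thus $Z$ is stable under left multiplication by every $U_{\alpha,x}$, and $P_x\subset H_x^+H_x^-N_x$. By (1), if $un\in P_x$ with $u\in U^+$ and $n\in N$, then $u\in H_x^+$ and $n\in N_x$. The same holds with the signs exchanged.

In particular $U_x^\pm\subset H_x^\pm$, which gives (A1) for $(U_x^\pm)$. Property (A2) is clear. Applying the first argument to this family gives the decomposition of $P_x$. ∎

A *cell* of a finite set of walls is an intersection of closed half-spaces, one for each wall.

**Lemma 3.3.** *For $g\in G$ there is a finite set of walls with the following property. For each of its cells $F$, we can write $g=unk$, where $u\in U^+$, $n\in N$, and $k$ is a product of root elements $v$ with $F\subset D(v)$. If $g\in G^0=\langle U_\alpha:\alpha\in\Phi\rangle$, we may take $n$ to be a product of elements $m(v)$. The same holds for $U^-$.*

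*Proof.* The property is preserved under left multiplication by $T$ and $U^+$. Let $m=m(v)$ with $v\in U_{\alpha_i}^*$, and write $u=qa$ with $q\in Q_i^+$ and $a\in U_{\alpha_i}$. Since $mqm^{-1}\in U^+$, it remains to treat $man$, with $a\ne1$.

Add the wall of $n^{-1}an$ to the set. On $D(n^{-1}an)$ use $man=mn\,(n^{-1}an)$. On the other side use
$$man=(ma'^{-1}m^{-1})\cdot m\,m(a)\,n\cdot(n^{-1}a''^{-1}n).\qquad∎$$

Let $Y$ be the quotient of $G\times\mathbb A$ in which $(g,x)\sim(h,y)$ if $y=nx$ and $g^{-1}hn\in P_x$ for some $n\in N$. Write $gx$ for the class of $(g,x)$.

By the two lemmas, the formula $\rho_\pm(ux)=x$, for $u\in U^\pm$, defines maps $\rho_\pm:Y\to\mathbb A$. For each $g$, the map $x\mapsto\rho_\pm(gx)$ agrees on each cell with an element of $N$.

**Lemma 3.4.**

(a) *For $y\in Y$ and $n\in N$, we have $\rho_+(y)\le n^{-1}\rho_\pm(ny)\le\rho_-(y)$.*

(b) *Given $g\in G$ and $x\in\mathbb A$, we can write $g=uu^-n$ with $u\in U^+$, $n\in N$ and $u^-\in U^-_{nx}$. Then $\rho_+(gy)\le\rho_-(ny)$ for all $y\in Y$, with equality at $y=x$. The same holds with signs and inequalities reversed.*

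(c) *If $\rho_+(y)=\rho_-(y)=x$, then $\rho_\pm(gy)=\rho_\pm(gx)$ for all $g\in G$.*

*Proof.* (a) Write $y=ux$ with $u\in U^-$, and fix $\xi\in C$. The map
$$t\mapsto n^{-1}\rho_\pm\bigl(nu(x-t\xi)\bigr)+t\xi$$
is piecewise affine with derivatives $\xi-w\xi\ge0$. It equals $x$ for large $t$, because $u$ then fixes $x-t\xi$. Taking $t=0$ gives the upper bound. The lower bound is symmetric.

(b) By Lemma 3.3, $g\in U^+P_{n_0x}n_0$ for some $n_0\in N$. Lemma 3.2 then gives the decomposition. By (a),
$$\rho_+(gy)=\rho_+(u^-ny)\le\rho_-(u^-ny)=\rho_-(ny).$$
At $y=x$ both sides equal $nx$.

(c) By (a), $\rho_\pm(ny)=nx$ for all $n$. By (b), $\rho_+(gy)\le\rho_+(gx)$ and $\rho_-(gy)\ge\rho_-(gx)$ for all $g$. Choose $u\in U^+$ with $ugy\in\mathbb A$. Then
$$\rho_+(gy)=\rho_-(ugy)\ge\rho_-(ugx)\ge\rho_+(ugx)=\rho_+(gx).$$
The other sign is symmetric. ∎

Define $X$ by identifying $y,y'\in Y$ whenever $\rho_\pm(gy)=\rho_\pm(gy')$ for all $g$ and both signs. Then $G$ acts on $X$, the space $\mathbb A$ embeds in $X$, and $\rho_\pm$ descend to $X$. By (c),
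$$\mathbb A=\{y\in X:\rho_+(y)=\rho_-(y)\}.\tag{2}$$
The apartments are the sets $g\mathbb A$. We may take $g\in G^0$, since $G=G^0T$.

**Proof of (M1).** Put $f_\pm(x)=\rho_\pm(gx)$ and $E=\{x\in\mathbb A:gx\in\mathbb A\}$. By Lemma 3.4(b), at each point $f_+$ is touched from above by an affine map. So $f_+$ is concave for $\le$, and likewise $f_-$ is convex.

By (2), $E$ is the zero set of the convex non-negative map $f_--f_+$. Hence $E$ is convex, and $g|_E=f_\pm|_E$ is affine. Some cell contains a relatively open part of $E$, so $g|_E=n|_E$ for an element $n$ given by Lemma 3.3.

On each cell, $f_--f_+$ is affine and non-negative, so its zero set there is a face of the cell. Thus $E$ is a closed convex union of faces of a finite arrangement of walls. Such a set is an intersection of half-spaces of the arrangement.

The element $gn^{-1}$ maps $\mathbb A$ onto $g\mathbb A$ and fixes $\mathbb A\cap g\mathbb A=nE$. For $g\in G^0$, the element $n$ acts through the affine Weyl group. So the charts given by $G^0$ are compatible, (M1) holds, and $G^0$ is strongly transitive.

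For $u\in U_{\alpha_i}$ and $x\notin D(u)$ we have $\rho_+(ux)=x\ne m(u)x=\rho_-(ux)$. So $\mathbb A\cap u\mathbb A=D(u)$, which gives thickness.

An element fixing the germ of $\pm C$ lies in $TU^\pm$, by the Bruhat decomposition. This identifies the sector germs with the chambers of the twin building of $G$, compatibly with apartments.

**Lemma 3.5.** *Let $J$ be spherical and $l\in L_J$. There is a finite set of apartments such that any $x\in\mathbb A$ and $y\in l\mathbb A$ lie together in one of them.*

*Proof.* Lemmas 3.2–3.4 apply to $L_J$, with the admissible family $U_x^\pm\cap U_J^\pm$. On $L_J\mathbb A$ its retractions agree with those of $G$.

Let $\lambda$ be half the sum of the roots in $\Phi_J^+$. For a chamber $d=hTU_J^+$ of the spherical building of $L_J$, put $\beta_d(z)=\lambda(\rho_+(h^{-1}z))$ for $z\in L_J\mathbb A$. This function is well defined up to a constant.

Opposite chambers $d,d'$ determine an apartment $A(d,d')$. By Lemma 3.4(a) and (2), the function $\beta_d+\beta_{d'}$ attains its maximum exactly on $A(d,d')$. Indeed, for the standard pair it is $\lambda\circ(\rho_+-\rho_-)$ plus a constant.

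Lemma 3.4(b) also gives the following. Given a chamber $d$ and a point $z\in h\mathbb A$ with $h\in L_J$, some chamber $d'$ of $h\mathbb A$ is opposite to $d$ and satisfies $z\in A(d,d')$.

Put $\delta(d)=\beta_d(x)-\beta_d(y)$, and choose $d$ maximizing $\delta$ among the finitely many chambers of $\mathbb A$. Choose $d'$ in $l\mathbb A$ with $y\in A(d,d')$, and then $c$ in $\mathbb A$ with $x\in A(c,d')$. Then
$$0\ge\delta(d)+\delta(d')\ge\delta(c)+\delta(d')\ge0.$$
So equality holds, and $x\in A(d,d')$. There are finitely many pairs $(d,d')$. ∎

**Proof of (M2).** Let $\mathfrak F$ be a face or chimney germ, with local face $\operatorname{germ}_z(z+F_0)$ and direction $F$. Put $z_m=z+\xi_0/m+m\xi$, where $\xi_0\in F_0$ and $\xi\in F$; for a face take $\xi=0$. We call $(z_m)$ a *test sequence*.

A half-apartment containing infinitely many $z_m$ contains $\mathfrak F$. By (M1), so does any apartment containing infinitely many $z_m$. It also follows that $\mathfrak F$ lies in a cell of any finite set of walls.

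We may assume that the splayed germ $\mathfrak R$ lies in $\mathbb A$, and that its direction is the face of $C$ of spherical type $J$. By Lemma 3.3, the other filter is $ql\mathfrak F$ with $q\in Q_J^+$, $l\in U_J^+$ and $\mathfrak F\subset\mathbb A$.

Since $N_J$ normalizes $Q_J^+$, the element $q$ fixes a translate of $wC$ for each $w\in W_J$. By the proof of (M1), its fixed set in $\mathbb A$ is therefore a finite intersection of half-spaces $\gamma+k\ge0$ with $\gamma\in\Phi^+\setminus\Phi_J$. So $q$ fixes $\mathfrak R$.

Apply Lemma 3.5 to the $m$-th terms of test sequences of $\mathfrak R$ and $l\mathfrak F$. One apartment $A$ works for infinitely many $m$, so it contains both filters. Then $qA$ contains $\mathfrak R$ and $ql\mathfrak F$.

**Necessity and uniqueness.** Let $X'$ be a masure of the datum. We claim:
$$\text{if }u\in U^+\text{ fixes }x\in\mathbb A,\text{ then }\pi_i(u)\in U_{\alpha_i,x}.\tag{3}$$
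Write $u=qa$ with $q\in Q_i^+$ and $a=\pi_i(u)$. The retraction $\rho$ centred at the germ of $r_iC$ is invariant under $Q_i^+$ and $U_{-\alpha_i}$. If $x\notin D(a)$, then
$$x=\rho(ux)=\rho(a'^{-1}m(a)x)=m(a)x,$$
which is false. This proves (3), without using (V3).

By (3) and its negative counterpart, the family $P_x\cap U^\pm$ is admissible. The natural surjection $Y\to X'$ commutes with $G$ and with $\rho_\pm$. By Lemma 2.1, its fibres are exactly those of $Y\to X$. This completes the proof of Theorem 3.1. ∎

## 4. Proof of Theorem B

We construct $H_x^+$; the other sign is symmetric.

Let $E_i\le U_{\alpha_i}$ be subgroups, and put $E_J=\langle E_i:i\in J\rangle$. Moving the letters from $E_i$ to one end of a word gives
$$E_I=E_i\ltimes(E_I\cap Q_i^+),\qquad E_I\cap Q_i^+=\langle E_{\{i,j\}}\cap Q_i^+:j\ne i\rangle.\tag{4}$$
So (A2) reduces to a generation statement in rank 2.

For a discrete valuation that statement can fail at non-special points, already in type $A_2$. We will handle this by extending scalars inside the rank 2 residues.

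### 4.1. Rank two

Let $J$ be irreducible of rank 2. List the roots of $\Phi_J^+$ in their natural order $\gamma_1,\dots,\gamma_n$, where $n\in\{3,4,6\}$. Put $\gamma_{k+n}=-\gamma_k$, $U_k=U_{\gamma_k}$ and $U_{[a,b]}=U_a\cdots U_b$. For $a_1\in U_1^*$ and $a_n\in U_n^*$, write
$$a_1a_na_1^{-1}=a_2a_3\cdots a_n,\qquad a_k\in U_k.\tag{5}$$

The following is a form of the shift lemma [TW, 6.4].

**Lemma 4.1.** *We have $a_2=m(a_1)a_nm(a_1)^{-1}$. For $1\le k<n$, the map $(a_1,a_n)\mapsto(a_k,a_{k+1})$ is a bijection onto $U_k^*\times U_{k+1}^*$. All the walls $\partial D(a_k)$ contain $\partial D(a_1)\cap\partial D(a_n)$.*

*Proof.* Put $a_{n+1}=a_1'^{-1}$ and $b=m(a_1)a_nm(a_1)^{-1}\in U_2$. As $U_{n+1}$ commutes with $U_n$, the left side of (5) equals $a_{n+1}ba_{n+1}^{-1}$, which lies in $bU_{[3,n]}$. So $b=a_2$, and
$$a_2^{-1}a_{n+1}a_2=a_3\cdots a_{n+1}.$$
This is (5) with the indices shifted. The map $(a_1,a_n)\mapsto(a_2^{-1},a_{n+1})$ is bijective, and by (V2) it preserves the intersection of the two walls. The map $(a_1,a_n)\mapsto(a_1,a_2)$ is also bijective. Now iterate. ∎

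**Lemma 4.2.** *Let $E\le U_J^+$ and $Z\subset U_b$. Suppose that, for each $a\ne b$, every $z\in Z$ can be written $\theta(z')z'^{-1}$, where $z'\in Z$ and $\theta$ is an automorphism of $U_J^+$ that preserves $E$ and all the $U_k$ and is trivial on $U_a$. If the projection of some $E\cap U_{[a,b]}$ or $E\cap U_{[b,a]}$ to $U_b$ contains $Z$, then $Z\subset E$.*

*Proof.* The projections to the two end factors are homomorphisms. Replacing $e$ by $\theta(e)e^{-1}$ removes the factor $U_a$, and the resulting elements still project onto a set containing $Z$. Induct on $|a-b|$. ∎

### 4.2. Dense valuations

Let $U_{\alpha,x+}$ be the group of those $u\in U_\alpha$ for which $x$ is interior to $D(u)$.

**Lemma 4.3.** *If the valuation is dense, the group $E=\langle U_{1,x+},U_{n,x+}\rangle$ equals $\prod_kU_{k,x+}$.*

*Proof.* The inclusion $\subset$ follows from (V3).

Let $1<k<n$ and $1\ne a_k\in U_{k,x+}$. By density, we can choose $a_{k+1}$ whose wall meets that of $a_k$ at a point $z$ with $\gamma_1(x-z)>0$ and $\gamma_n(x-z)>0$. By Lemma 4.1, $a_k$ then occurs in a relation (5) with all $a_l\in U_{l,x+}$. In particular,
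$$a_2\cdots a_{n-1}\in E.\tag{6}$$
This settles $n=3$.

Let $n=4$ and $1\neq b\in U_{3,x+}$. By density, choose $a_3\in U_{3,x+}$ of smaller valuation than $b$, and choose $a_2$ as in (6). The elements $a_3$ and $a_3b$ have the same wall. So Lemma 4.1 also gives $a_2a_3b\in E$, and hence $b\in E$. The group $U_{2,x+}$ is treated symmetrically.

Let $n=6$. By the classification of Moufang hexagons [TW, 16.8, 17.5], the $U_k$ are vector spaces over a field $F$, and the commutator relations are homogeneous for the $G_2$ root grading. So the split torus of $G_2(F)$ acts on $U_J^+$.

The long root groups form a system of type $A_2$ over $F$, on which $\varphi$ defines a dense valuation $\omega$ of $F$. Scalar multiplication on any $U_k$ is induced by the torus of this $A_2$. By (V2), multiplication by $\lambda\in F^*$ therefore shifts $\varphi_{\gamma_k}$ by a fixed positive multiple of $\omega(\lambda)$.

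For $a\ne b$, choose a cocharacter that is trivial on $U_a$ and acts on $U_b$ by $\lambda^e$, with $1\le e\le3$. Take $\lambda=1+\varepsilon$ with $\omega(\varepsilon)>0$. The resulting automorphism preserves $E$, and $\omega(\lambda^e-1)\to0$ as $\omega(\varepsilon)\to0$. So the first hypothesis of Lemma 4.2 holds for $Z=U_{b,x+}$.

By (6) we get $U_{2,x+},U_{5,x+}\subset E$. Then (6) gives $a_3a_4\in E$, and a second application gives $U_{3,x+},U_{4,x+}\subset E$. ∎

Put $E_x=\langle U_{\alpha_i,x+}:i\in I\rangle$ and $F_x=E_x\cap Q_i^+$. By (4) and Lemma 4.3, $F_x$ is generated by the $U_{\gamma,x+}$ with $\gamma\in\bigcup_j\Phi^+_{\{i,j\}}\setminus\{\alpha_i\}$. This set of roots is $r_i$-invariant, so $nF_xn^{-1}=F_{nx}$ for $n\in N_i$. Also $F_x\subset F_{x+\eta}$ for $\eta\in\overline C\cup r_i\overline C$.

Define
$$H_x^+=\bigcap_{\xi\in C}E_{x+\xi}.$$
Then (A1) follows from (4). Take $\zeta$ in the open panel between $C$ and $r_iC$. The monotonicity just noted gives $H_x^+\cap Q_i^+=\bigcap_{\varepsilon>0}F_{x+\varepsilon\zeta}$. Since $r_i\zeta=\zeta$, (A2) follows. Theorem 3.1 now proves the dense case.

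### 4.3. Locally algebraic valuations

**Lemma 4.4.** *Let $\mathbf G$ be an absolutely simple group of rank 2 over an infinite field $k$, or a Chevalley group over a local ring $k$ with infinite residue field. Let $\mathbf U$ be the unipotent radical of a minimal parabolic subgroup. For every commutative $k$-algebra $R$, the group $\mathbf U(R)$ is generated by the $R$-points of the simple root groups.*

*Proof.* Let $E$ be the subgroup they generate, and suppose first that the rank is 2.

For $a\ne b$, choose an element of the split torus that centralizes $\mathbf U_a$, and whose eigenvalues $\mu$ on $\operatorname{Lie}\mathbf U_b$ all have $\mu-1$ invertible. Conjugation by it satisfies the first hypothesis of Lemma 4.2 with $Z=\mathbf U_b(R)$.

Fix $a_1\ne1$ in $\mathbf U_1(k)$, with unit parameter in the Chevalley case. The formula for $a_2$ in Lemma 4.1 holds for all $a_n\in\mathbf U_n(R)$. Lemma 4.2 gives $\mathbf U_2(R)\subset E$, and symmetrically $\mathbf U_{n-1}(R)\subset E$.

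If $n=6$, number the roots so that $\gamma_6$ is long. The long root groups are one-dimensional, and $\mathbf U_4(R)=[\mathbf U_2(R),\mathbf U_6(R)]$. The component $a_3$ in (5) is linear in $a_6$, and its values over $k$ span $\mathbf U_3(k)$, by Lemma 4.1 or by Chevalley's formula. So $\mathbf U_3(R)\subset E$.

In higher rank, (4) now shows that the kernel of $E\to\mathbf U_{\alpha_i}(R)$ is normalized by a representative of $r_i$. Induction on height shows that $E$ contains all positive root groups. ∎

The last argument also applies to our root datum. So $U^+$ is generated by the simple root groups, and $Q_i^+$ is generated by the groups $S_{ij}=U^+_{\{i,j\}}\cap Q_i^+$.

**Gluing the residues.** An irreducible rank 2 residue cut by the wall of $\alpha$ identifies the permutation group induced by $\langle U_\alpha,U_{-\alpha}\rangle$ on a panel of that wall with $\mathbf H(K')^+$. Here $\mathbf H$ is adjoint and absolutely simple of rank one, over a finite separable extension $K'$ of the field $K$ of the residue.

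By Borel–Tits [BoT, 8.1], an isomorphism between two such groups is, in a unique way, a field homomorphism followed by a special isogeny. Apply this also to the inverse. A discretely valued field of positive characteristic is imperfect, so no Frobenius factor can occur in the composite. Hence both the field homomorphism and the isogeny are isomorphisms.

The valuation of $K'$ is recovered, up to scale, from the action of the split torus on $\varphi_\alpha$. So the valued field $K'$ and the group $\mathbf H$ do not depend on the residue, and conjugation by $N$ respects them.

**Polynomial functions.** The fields of the residues are thus linked by finite extensions. Embed them in a complete algebraically closed valued field $\Omega$ with value group $\mathbb R$. Let $\mathcal O$ be its valuation ring. Let $\Sigma(K)$ be the set of embeddings $K\to\Omega$ that preserve the valuation up to a positive factor.

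Let $\mathbf U$ be a $K$-variety isomorphic to an affine space. Call a function $\mathbf U(K)\to\Omega$ *polynomial* if it lies in the $\Omega$-algebra generated by the functions $\sigma\circ f$, with $f\in K[\mathbf U]$ and $\sigma\in\Sigma(K)$.

Let $\Sigma'$ be a set of representatives of $\Sigma(K)$ modulo powers of Frobenius; in characteristic 0, put $\Sigma'=\Sigma(K)$. By the theorems of Dedekind and Artin [La, VI, §§4, 12], the elements of $\Sigma'$ are algebraically independent functions on $K$. So the set of $\Omega$-points of the algebra of polynomial functions is
$$\widehat U=\prod_{\sigma\in\Sigma'}\mathbf U^\sigma(\Omega).$$

These notions are unchanged by finite separable Weil restriction. By the gluing argument, they are therefore intrinsic to each $U_\alpha$. On products of root groups we use the tensor product of these algebras. Polynomial maps extend uniquely to $\Omega$-points, and identities between them persist. In particular we obtain groups $\widehat U_\alpha$, $\widehat U_J^+$ for $|J|=2$, and $\widehat S_{ij}$.

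**Integral points.** Consider an irreducible residue with group $\mathbf G$ and maximal split torus $\mathbf S$. Under our hypotheses, each $\sigma$ gives a canonical equivariant embedding of the Bruhat–Tits building of $\mathbf G(K)$ into that of $\mathbf G^\sigma(\Omega)$ [RTW, 1.3.4].

The embedding has the following description. Choose a maximal $K$-torus $\mathbf T\supset\mathbf S$ containing a maximal unramified-split torus [BT84, 5.1.12]; in the split case take $\mathbf T=\mathbf S$. The apartment of $\mathbf S$ is mapped onto the Galois-fixed part of the apartment of $\mathbf T$.

A point $x\in\mathbb A$ determines a point of the apartment of $\mathbf S$. Let $\widehat U_{\alpha,x}$ be the product over $\sigma\in\Sigma'$ of the stabilizers of its images in $\mathbf U_\alpha^\sigma(\Omega)$. Each factor is a product of closed balls in the absolute root groups.

This description is unchanged on passing to the rank one Levi subgroup, passing to its adjoint group, or undoing a Weil restriction. So $\widehat U_{\alpha,x}$ does not depend on the residue, and
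$$n\widehat U_{\alpha,x}n^{-1}=\widehat U_{n\alpha,nx},\qquad \widehat U_{\alpha,x}\cap U_\alpha=U_{\alpha,x}.\tag{7}$$
Taking products gives groups $\widehat U^+_{J,x}$ and $\widehat S_{ij,x}$.

For $J=\{i,j\}$ we have two properties:

- **(G1)** The identity map of $U_J^+$ is a finite product of polynomial maps with values in $U_{\alpha_i}$ or $U_{\alpha_j}$.
- **(G2)** The group $\widehat U^+_{J,x}$ is generated by $\widehat U_{\alpha_i,x}$ and $\widehat U_{\alpha_j,x}$.

Both are clear for reducible $J$. Otherwise, (G1) is Lemma 4.4 with $R=K[\mathbf U]$.

For (G2), note that every point is special over $\Omega$. So $\widehat U^+_{J,x}$ is the group of $R$-points of the unipotent radical of a standard parabolic subgroup of a Chevalley group, with $R=\mathcal O^{\Sigma'}$. The subgroup generated by the two relative root groups is normalized by the positive root groups of the Levi factor. Together with these, it contains all absolute simple root groups. Lemma 4.4 now gives (G2).

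**The admissible family.** Let $\Gamma$ be either $U^+$, with the generating subgroups $U_J^+$ ($|J|=2$), or $Q_i^+$, with the generating subgroups $S_{ij}$.

Call $f:\Gamma\to\Omega$ *$x$-bounded* if, for every finite sequence $\Gamma_1,\dots,\Gamma_m$ of generating subgroups, the function $f(g_1\cdots g_m)$ is polynomial and its extension maps $\prod_k\widehat\Gamma_{k,x}$ into $\mathcal O$. Put
$$\Gamma[x]=\{g\in\Gamma: f(g)\in\mathcal O\text{ for all $x$-bounded }f\}.$$

This is a subgroup. Indeed, let $f$ be $x$-bounded and $h\in\Gamma[x]$. For $\hat w\in\prod_k\widehat\Gamma_{k,x}$, the function sending $g$ to the value of the polynomial $f(g\,\cdot)$ at $\hat w$ is $x$-bounded. Its value at $h$ therefore lies in $\mathcal O$. Hence $f(h\,\cdot)$ is $x$-bounded, which gives closure under products. Closure under inverses holds because $g\mapsto f(g^{-1})$ is $x$-bounded.

Put $H_x^+=U^+[x]$. By (G1) and (G2), boundedness on $U^+$ can be tested on sequences of simple root groups alone.

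If $f$ is polynomial on $U_{\alpha_i}$ and integral on $\widehat U_{\alpha_i,x}$, then $f\circ\pi_i$ is $x$-bounded. Such functions cut out the polydisc $\widehat U_{\alpha_i,x}$. So (7) gives $\pi_i(H_x^+)\subset U_{\alpha_i,x}\subset H_x^+$, which is (A1).

An $x$-bounded function on $U^+$ restricts to one on $Q_i^+$. Conversely, let $f$ be $x$-bounded on $Q_i^+$, and put $\tilde f(g)=f(g\,\pi_i(g)^{-1})$. If $g$ is a word in simple root elements, then $g\,\pi_i(g)^{-1}$ is the product of its letters from the $U_{\alpha_j}$, $j\ne i$, each conjugated by the product of the preceding letters from $U_{\alpha_i}$. Each factor is a polynomial map into some $S_{ij}$ that preserves integral points. So $\tilde f$ is an $x$-bounded extension of $f$.

Therefore $H_x^+\cap Q_i^+=Q_i^+[x]$. The group $N_i$ normalizes each $S_{ij}$, so (7) gives (A2). Theorem 3.1 completes the proof of Theorem B. ∎

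## 5. Proof of Theorem A

Let $X$ be thick of higher rank, and put $\Delta=\partial X$. The panels of $\Delta$ are infinite, and its irreducible rank 2 residues are Moufang [Ti92, 5.6]. So $\Delta$ satisfies condition (co) of [MR]. It follows that $\Delta$ is Moufang, and that the chambers opposite any given chamber form a gallery-connected set [MR; AB, Ch. 8].

As in Tits's argument for buildings [Ti86], we use perspectivities to lift root automorphisms.

For a chamber $d$, identify all apartments containing $d$ by the isomorphisms fixing its germ. This gives an affine space $\mathbb A_d$ over $V$, in which $d$ has direction $\pm C$, and a retraction $b_d:X\to\mathbb A_d$. By Lemma 2.1, the maps $b_d$ separate points.

An apartment containing $d$ and $e$ gives an isomorphism $\iota_{de}:\mathbb A_d\to\mathbb A_e$. By (M1) it does not depend on the apartment. Its linear part depends only on the Weyl distance or codistance of $d$ and $e$.

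If $d,e,f$ are distinct chambers of a panel of type $i$, the wall tree shows:
$$\iota_{fd}\iota_{ef}\iota_{de}\text{ is the reflection, with linear part }r_i,\text{ in the wall where }d,e,f\text{ branch.}\tag{8}$$

Let $g\in\operatorname{Aut}(\Delta)$. A *lift of $g$ on a set $S$ of chambers* is a family of $V$-equivariant maps $g_d:\mathbb A_d\to\mathbb A_{gd}$, $d\in S$, such that $g_e\iota_{de}=\iota_{gd,ge}\,g_d$ for all $d,e\in S$. From now on, let $g\in U_\alpha$.

**Step 1: $g$ lifts on each rank 2 residue $R$ of $\Delta^+$.** Let $J$ be the type of $R$, and let $p$ be the projection between two opposite residues of type $J$.

Any chambers $d,e$ of the first residue lie in a twin apartment with $pd$ and $pe$. To see this, choose an apartment of that residue containing $d$ and $e$, let $d^*$ be opposite to $d$ in it, and take the twin apartment spanned by $d$ and $pd^*$. Hence the maps $\iota_{d,pd}$ intertwine the $\iota_{de}$ with the $\iota_{pd,pe}$. Their linear part is the longest element of $W_J$. So any composite of an even number of such projections has a lift.

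The orbit $W\alpha$ is symmetric. It is not contained in $\Phi_J$, because the diagram is connected and $J\ne I$. So the standard apartment meets some positive $J$-residue $R_0$ inside the root $\alpha$. Then $g$ lies in the unipotent radical of $R_0$, and so fixes $R_0$ pointwise.

Passing through a residue opposite to both $R$ and $R_0$ gives a composite of two projections $q:R\to R_0$. Now $g|_R=(gqg^{-1})^{-1}\circ q$ is a composite of four projections.

**Step 2: $g$ lifts on $\Delta^+$.** A lift on a residue is determined by one of its members $g_d$. By (8), the members $g_d$ of lifts on the $i$-panel of $d$ form a coset of $\ker\alpha_i$.

Those of lifts on the $\{i,j\}$-residue form the intersection of the two corresponding cosets. Indeed, they form a non-empty subset of it that is stable under $\ker\alpha_i\cap\ker\alpha_j$.

Let $\mathcal T_d$ be the intersection of all $|I|$ cosets. As the simple roots are independent, it is a coset of $V_0$. Its elements extend to lifts on every rank 2 residue containing $d$.

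Hence transport to an adjacent chamber $e$ maps $\mathcal T_d$ onto $\mathcal T_e$, and transport around a closed gallery in a rank 2 residue is trivial. Buildings are simply 2-connected, so we obtain a family $(g_d)_{d\in\Delta^+}$ compatible with adjacency. It is compatible with all $\iota_{de}$, as one sees along a gallery inside an apartment.

**Step 3: $g$ acts on $X$.** For an apartment $A$, let $gA$ be the apartment with boundary $g\,\partial A$. The maps $g_d$, for $d$ a positive chamber of $A$, all define the same affine map $g_A:A\to gA$.

Call two apartments *neighbours* if they correspond to lines with exactly one common end in some wall tree. By (8), $g_d$ carries branching walls to branching walls. So $g_A$ preserves walls, and $g_A=g_B$ on $A\cap B$ whenever $A$ and $B$ are neighbours.

Let $d$ be a negative chamber. The chambers opposite $d$ are gallery-connected, so the apartments containing $d$ are connected by chains of neighbours. Hence the $g_A$ induce a single map $g_d:\mathbb A_d\to\mathbb A_{gd}$ in this case too.

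Now let $x\in A$, and let $d$ be any chamber. There is a chain of neighbours, all containing $x$, from $A$ to an apartment containing $d$. To build it, follow a gallery from $\partial A$ to $d$. At each step use the fact that a line in a tree is covered by the two lines joining its ends to a third end.

It follows that $b_{gd}(g_Ax)=g_db_d(x)$ for all $d$. Since the retractions separate points, $g_Ax$ does not depend on $A$, and the resulting map $\hat g:X\to X$ is injective. It maps each $A$ isomorphically onto $gA$, so it is an automorphism. We are still free to modify it by an element of $V_0$.

**Step 4: the root datum.** Choose the base chamber $c$ of $\partial\mathbb A$ so that $\alpha=\alpha_j$ is simple. Then $g_c$ is a translation by some vector $\eta$.

The element $g$ fixes pointwise the $i$-panel of $c$ for each $i\ne j$, so $\alpha_i(\eta)=0$. If $k$ is joined to $j$ in the diagram, $g$ also fixes pointwise the $j$-panel of $r_kc$, so $(r_k\alpha_j)(\eta)=0$. Thus $\eta\in V_0$, and we normalize $\hat g$ so that $\eta=0$.

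For $g\neq1$, the fixed set of $\hat g$ in $\mathbb A$ is then the half-apartment $D(g):=\mathbb A\cap g\mathbb A$.

An automorphism that fixes a sector germ pointwise and is trivial on $\Delta$ is trivial, because the apartments containing that germ cover $X$. So $\hat g$ is the unique lift of $g$ fixing $D(g)$. For the same reason, every relation among root groups whose roots contain a common chamber lifts. This covers the group laws and the commutator relations of prenilpotent pairs.

By uniqueness, $m(\hat u)=\hat u'\hat u\hat u''$ permutes the lifted root groups as required. Let $G$ be the group generated by the lifts, and let $T$ be the fixator of $\partial\mathbb A$ in $G$. The remaining RGD axioms are inherited from $\Delta$.

**Step 5: the valuation.** The sets $D(u)$ define the maps $\varphi_\alpha$. By thickness and the Moufang property, their boundaries are all the walls. Axiom (V1) and the equivariance in (V2) are clear.

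Let $e_\pm$ be the ends of the line of $\mathbb A$ in the wall tree of $\alpha$, with $U_{\pm\alpha}$ fixing $e_\pm$. Since $m(u)$ exchanges them, $u'^{-1}e_+=ue_-$ and $u''e_+=u^{-1}e_-$. So $u$, $u'$ and $u''$ have the same wall. The element $m(\hat u)$ fixes this wall pointwise, which completes (V2).

For (V3), write the commutator as an ordered product $u_1\cdots u_r$ of elements of the intermediate root groups. It fixes $x$. Choose a positive system in which the root of $u_1$ is simple and the other roots are positive. By (3), $u_1$ fixes $x$. Continue by induction.

Finally, $G$ is transitive on twin apartments. So $X$ is a masure of this valued root datum, and Theorem 3.1 gives strong transitivity. ∎

## 6. Proof of Theorem C

The definition of a valuation also makes sense on $\overline{\mathbb A}=\mathbb A/V_0$. A *valued twin building* is a Moufang twin building together with a valuation, on $\overline{\mathbb A}$, of the root datum generated by its root groups. An isomorphism is an isomorphism of twin buildings that matches the root groups, and matches the $D(u)$ up to one translation.

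By Theorem A, every thick masure of higher rank defines a valued twin building.

**Proof of (1).** Suppose $X$ and $X'$ have the same valued twin building. Consider the subgroup of $\operatorname{Aut}(X)\times\operatorname{Aut}(X')$ generated by the pairs of lifts of root elements. By Step 4 it carries a root datum. Its elements $m(u)$ act on the two standard apartments by the same reflections. So $X$ and $X'$ are masures of one valued root datum, and Theorem 3.1 gives $X\cong X'$. ∎

For existence we must pass from $\overline{\mathbb A}$ to $\mathbb A$.

**Lemma 6.1.** *A valued root datum on $\overline{\mathbb A}$ lifts to one on $\mathbb A$, with the same root groups and the same $\varphi_\alpha$, in a central extension of $G$ by $V_0$.*

*Proof.* For spherical $J$, put $G_J=L_JU^+$ and $V_J=\sum_{i\in J}\mathbb R\alpha_i^\vee$. Then $V_J\cap V_0=0$.

The elements of $T\cap\langle U_\alpha:\alpha\in\Phi_J\rangle$ are products of elements $m(u)$ of $L_J$. So the translation map of $T$ extends to a homomorphism $G_J\to V/(V_J+V_0)$ that is trivial on root groups. Let $\tilde G_J$ be its fibre product with $V/V_J$. These are compatible central extensions of the $G_J$ by $V_0$.

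The simple complex of groups $(\tilde G_J)$ has the same local developments as $(G_J)$. The development of the latter is the Davis realization of $\Delta^+$, which is CAT(0). By [BH, II.12.28], the $\tilde G_J$ embed in their direct limit. That limit is a central extension of $\varinjlim G_J=G$ by $V_0$.

The preimage $\tilde N_J$ of $N_J$ acts on $\overline{\mathbb A}$ and on $\mathbb A/V_J$. It therefore acts on their fibre product over $\mathbb A/(V_J+V_0)$, which is $\mathbb A$. As $W=\varinjlim W_J$, these actions combine to an action of the preimage $\tilde N$ of $N$.

Lift $U^+$ and each $U_{-\alpha_i}$ by $u\mapsto(u,0)$. The group $\tilde N_i$ normalizes the lift of $Q_i^+$ and permutes the lifts of $U_{\pm\alpha_i}$. By induction on length in $W$, the $\tilde N$-conjugates of the lifted simple root groups give a single lift of each $U_\alpha$, which is the given one for $\alpha>0$.

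Every prenilpotent pair is conjugate to a positive pair, and $(m(u),0)$ acts as the required reflection. So all the axioms lift. ∎

**Proof of (2).** Combine (1), Lemma 6.1 and Theorem B. ∎

**Proof of (3).** Let $X$ be locally finite and complete. By Theorem A, each irreducible rank 2 residue carries a discrete valuation whose root groups are complete and have finite filtration quotients. By the classification of locally finite Bruhat–Tits buildings [Ti86, §15; We, Chs. 17 and 28], the residue and its valuation come from an absolutely simple group over a local field.

Conversely, let $\Delta$ have such residues. As in §5, it is Moufang. Isomorphisms of local fields preserve valuations. So the gluing argument of §4.3 gives each $U_\alpha$ a canonical surjection $U_\alpha^*\to\mathbb Z$, defined up to an additive constant. We show that these maps come from a valuation, unique up to translation.

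Fix the constants for the simple roots. Choose $u_i$ with $\varphi_{\alpha_i}(u_i)=0$, and put $m_i=m(u_i)$. The rank 2 Bruhat–Tits apartments determine the integers $\alpha_k(\alpha_i^\vee)$, and hence the Cartan matrix.

Axiom (V2) now forces the action of $N$ on $\overline{\mathbb A}=\mathbb R^I$. The element $m_i$ must act by $r_i$. An element $t\in T$ shifts each $\varphi_{\alpha_k}$ by a constant, and must act by the corresponding translation $\nu(t)$.

These assignments respect the defining relations of $N$:

- The $m_i$ satisfy the braid relations [TW, 6.9].
- We have $\nu(m_i^2)=1$. For $u\in U_{\alpha_i}^*$, the translation $\nu(m_im(u)^{-1})$ is the product of the two corresponding reflections. The $k$-th coordinate of each statement is checked in the $\{i,k\}$-residue.
- Taking $u=tu_it^{-1}$ gives $\nu(m_itm_i^{-1})=r_i\nu(t)r_i$.

For simple root elements $u$ and $n\in N$, put $D(nun^{-1})=nD(u)$. This is consistent. Indeed, an element of $W$ that sends a simple root to a simple root is a product of elements of standard rank 2 subgroups, each sending the current simple root to a simple root. For those elements, consistency holds in the residue.

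Axioms (V1)–(V3) now reduce to rank at most 2, where they hold. Lemma 6.1 and Theorem B give a masure. Its wall trees are the Bruhat–Tits trees of the rank one groups, so it is locally finite and complete. Uniqueness follows from (1). ∎

**Proof of (4).** The diagram contains $D_4$, so the residual projective planes are defined over a commutative field $K$. As the diagram is a tree, the twin building is that of the split Kac–Moody group over $K$ [Ti92, §6; MR].

A valuation of a root datum of type $A_2$ over $K$ comes, up to translation, from a valuation $\omega$ of $K$ [Ti86]. The diagram is connected, so one $\omega$ serves for all simple roots. By (V2), it determines the whole valuation. Conversely, each non-trivial $\omega$ occurs [Ro16], and $(K,\omega)$ is recovered from any valued $A_2$ residue. Now apply (1). ∎

## 7. Proof of Theorem D

We use Tits's construction of Moufang twin trees with trivial commutation relations [Ti90, §9]. Take the Cartan matrix with $a_{12}=a_{21}=-2$, and put $\delta=\alpha_1+\alpha_2$. Define two endomorphisms of $\mathbb Q^*$ by
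$$\chi_1(\lambda)=\operatorname{sign}(\lambda)\,\lambda^2,\qquad\chi_2(\lambda)=\lambda^2.$$

**The root datum.** Put $T=h_1(\mathbb Q^*)\times h_2(\mathbb Q^*)$. For $\{i,j\}=\{1,2\}$, let $L_i=\mathrm{SL}_2(\mathbb Q)\rtimes h_j(\mathbb Q^*)$. Here $h_i(\lambda)=\operatorname{diag}(\lambda,\lambda^{-1})$, and $h_j(\lambda)$ acts as conjugation by $\operatorname{diag}(\chi_i(\lambda)^{-1},1)$. In $L_i$, put
$$x_i(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad n_i=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$

Let $N=\langle T,n_1\rangle*_T\langle T,n_2\rangle$. Induce the $T$-modules $x_i(\mathbb Q)$ to $N$. Since $\Phi$ consists of two free $W$-orbits, this gives an $N$-module $\bigoplus_{\gamma\in\Phi}U_\gamma$. Put
$$A_i=\bigoplus_{k\ge0}U_{\alpha_i+k\delta},\qquad U^+=A_1*A_2.$$

The kernel $Q_i^+$ of $U^+\to U_{\alpha_i}$ is the free product of the groups $x_i(a)A_jx_i(-a)$, $a\in\mathbb Q$, and of $\bigoplus_{k\ge1}U_{\alpha_i+k\delta}=n_i\cdot A_j$. These factors are indexed by $L_i/TU_{-\alpha_i}$. So the action of $TU_{\alpha_i}$ on $Q_i^+$ extends to $L_i$, with $U_{-\alpha_i}$ centralizing $A_j$. Put
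$$G=(L_1\ltimes Q_1^+)*_{T\ltimes U^+}(L_2\ltimes Q_2^+).$$

The $N$-conjugates of the $x_i(\mathbb Q)$ define root groups in $G$. For $\gamma>0$ they are the groups $U_\gamma$ above. A prenilpotent pair is conjugate into one $A_i$, so its root groups commute. The other RGD axioms hold already in the two factors, which embed in $G$.

**The valuation.** Let $v$ be the 3-adic valuation, so that $v\circ\chi_i=2v$. Then $N$ acts on $\mathbb A$, with $n_i$ acting by $r_i$ and $h_i(\lambda)$ translating by $-v(\lambda)\alpha_i^\vee$. Put $\varphi_{\alpha_i}(x_i(a))=v(a)$, and extend by $N$-equivariance. This is a valuation, and it satisfies the commutator axiom for all prenilpotent pairs.

**The obstruction.** Let $g\in\mathrm{SL}_2(\mathbb Q)\subset L_i$ have second column $(b,d)$ with $d\ne0$. Then $g\in x_i(b/d)h_i(1/d)U_{-\alpha_i}$, so
$$g\,x_j(c)\,g^{-1}=x_i(b/d)\,x_j(\chi_j(d)c)\,x_i(-b/d).\tag{9}$$

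Both copies of $\mathrm{SL}_2(\mathbb Z)$ lie in $P_0$. Taking $i=1$, $(b,d)=(1,3)$ and $c=-1$ shows that $x_1(\tfrac13)x_2(-9)x_1(-\tfrac13)\in P_0$. Hence $P_0$ contains
$$k=x_2(1)\,x_1(\tfrac13)\,x_2(-1)\cdot x_2(-8)\,x_1(-\tfrac13)\,x_2(8).$$

Apply (9) to $g=n_2x_2(p)$, whose second column is $(-1,p)$, for $p=1$ and $p=-8$. We find that $k'=n_2kn_2^{-1}$ lies in $P_0\cap U^+$, and that
$$\pi_1(k')=x_1\!\left(\frac{\chi_1(1)-\chi_1(-8)}{3}\right)=x_1\!\left(\frac{65}{3}\right)\notin U_{\alpha_1,0}.$$
If a masure existed, this would contradict (3). ∎

The element $k'$ also rules out a good family of parahoric subgroups in the sense of [Ch; Ro17, §4]. For a good family, an element fixing both a point of $\mathbb A$ and a panel of $\partial\mathbb A$ must map the projection of that point into the standard line of the panel's tree. But $k'$ acts on the tree of $\alpha_1$ as $x_1(65/3)$, which moves the projection of $0$ off that line.
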